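\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\CS}{\mathcal S}
\newcommand{\CL}{\mathcal L}
\newcommand{\CG}{\mathcal G}
\newcommand{\CN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\title[The cutoff profile of Kac's walk]{The cutoff profile of Kac's walk via self-similar solutions of a kinetic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60J05; secondary 60J80, 82C40}
\keywords{Kac's walk, cutoff, total variation, Gibbs sampler on the simplex, smoothing transformation, self-similar solution}

\begin{document}

\begin{abstract}
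We prove that Kac's walk on the unit sphere of $\R^n$ has a cutoff in total variation from the worst starting point, and we determine its window and its profile. The distance to equilibrium falls from one to zero within $O(n)$ steps around $C_1n\log n-C_2n\log\log n$, for explicit constants $C_1\approx3.89$ and $C_2$. Inside this window we compute the distance from every starting point, in terms of a self-similar solution of a one-dimensional kinetic equation. To our knowledge, only the first order term was known, and only for the walk started from a coordinate vector. The results also cover the Gibbs sampler on the simplex, with any symmetric Dirichlet target. The proof combines the representation of the kinetic equation by weighted random trees with an approximation of the walk by a scale mixture.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the time that Kac's walk needs to reach equilibrium. The walk was introduced in \cite{Kac} as a model of a gas of $n$ particles. It is the Markov chain on the unit sphere of $\R^n$ which, at each step, selects two coordinates uniformly at random and rotates them by a uniform angle. Its squared coordinates form a Markov chain on the simplex $\Delta_n=\{w\in[0,1]^n:\sum_iw_i=1\}$, in which the selected pair is updated by the rule
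\begin{equation}\label{rule}
(w_i,w_j)\longmapsto\bigl(B(w_i+w_j),\,(1-B)(w_i+w_j)\bigr).
\end{equation}
Here $B$ is a fresh $\mathrm{Beta}(a,a)$ random variable and $a=1/2$.

We allow any $a>0$ and call \eqref{rule} the \emph{exchange chain}. Its invariant law $\pi_n$ is the Dirichlet distribution with parameters $(a,\dots,a)$. For $a=1$ it is the Gibbs sampler on the simplex studied in \cite{Smith}, that is, the Kipnis--Marchioro--Presutti model \cite{KMP} on the complete graph.

Let $k_{\mathrm{mix}}(\varepsilon)$ be the first step at which the total variation distance to equilibrium is at most $\varepsilon$ for all starting points. There is a \emph{cutoff} if the leading term of $k_{\mathrm{mix}}(\varepsilon)$, as $n\to\infty$, does not depend on $\varepsilon\in(0,1)$. Pillai and Smith \cite{PS} proved that $k_{\mathrm{mix}}(\varepsilon)$ is of order $n\log n$ for Kac's walk, which left the existence of a cutoff open. Jain and Mizgerd \cite{JM} recently established a cutoff for the walk started from a coordinate vector. Our aim is to settle the worst-case problem, and to find $k_{\mathrm{mix}}(\varepsilon)$ up to an error $o(n)$.

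The answer is expressed through the Kac-like equation
\begin{equation}\label{kin}
\partial_tF_t(x)+F_t(x)=\hat Q(F_t)(x),\qquad
\hat Q(F)(x):=\E\bigl[F(Bx)F((1-B)x)\bigr],
\end{equation}
and through one of its self-similar solutions, namely a function $\Phi$ such that
\begin{equation}\label{selfsim}
\Phi(x)=\int_0^1\hat Q(\Phi)(\tau^{-v}x)\,d\tau
\end{equation}
for a suitable $v>0$.

Our starting point is the method of Bassetti and Ladelli \cite{BL}, which goes back to McKean \cite{McKean}. They write the solution of an equation like \eqref{kin} as an expected product over the leaves of a weighted random recursive tree. They control the power sums of the weights by a spectral function, and by conditioning on the weights they obtain a scale mixture in the limit. We use these ideas in two ways.
\begin{itemize}
\item Estimates on the weights show that products of solutions of \eqref{kin}, evaluated along the $n$-particle chain, are almost martingales. This remains true at times when the tree has far more than $n$ leaves. It gives the law of the largest energy, and hence a lower bound on the distance.
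\item Given a suitable array of weights, the chain is close in total variation to an equilibrium sample with rescaled coordinates, whatever the starting point. This shows that the largest energy is the only obstruction to mixing.
\end{itemize}

The theorems are stated in Section~\ref{Smain} and compared there with earlier work. Section~\ref{Srep} gives the probabilistic representations of the equation and of the chain. Section~\ref{Slim} states the intermediate limit theorems, and Section~\ref{Sproofs} contains all the proofs.

\section{Main results}\label{Smain}

The parameter $a>0$ is fixed throughout. As in \cite{BL}, define the convex function $\CS$ and the spectral function $\mu$ by
\[
\CS(s):=\E[B^s+(1-B)^s]-1,\qquad \mu(s):=\frac{\CS(s)}s\qquad(s>0).
\]
Set $\gamma:=2\E[B(1-B)]=a/(2a+1)<1/2$. Expanding the powers gives
\begin{equation}\label{S23}
\CS(2)=-\gamma,\qquad \CS(3)=-3\gamma/2.
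\end{equation}
We write $\dtv(\nu,\nu')=\sup_A|\nu(A)-\nu'(A)|$, and $\dtv(X,Y)$ for the distance between the laws of $X$ and $Y$. The letter $C$ denotes constants which do not depend on $n$, on time or on the starting point.

\subsection{Cutoff and limit profile}

We first describe the self-similar solution which enters the theorems.

\begin{proposition}\label{Pself}
\textup{(i)} The function $\mu$ has a unique minimum point $s_*$. One has $2<s_*<3$, and $v:=-\mu(s_*)$ satisfies $\gamma/2<v\le17\gamma/32$.

\textup{(ii)} Let $F^*_t$ be the $[0,1]$-valued solution of \eqref{kin} with $F^*_0(x)=\I\{x\le1\}$, and let
\[
m(t):=a^{-1}e^{-vt}(vt)^{-3/(2s_*)}.
\]
There is a random variable $Z$ with values in $(0,\infty)$ such that, uniformly in $x\ge0$,
\begin{equation}\label{defPhi}
\lim_{t\to\infty}F^*_t\bigl(x/m(t)\bigr)=\Phi(x):=\E\bigl[\exp(-x^{s_*}Z)\bigr].
\end{equation}
Moreover,
\begin{equation}\label{tail}
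1-F^*_t\bigl(x/m(t)\bigr)\le Cx^2\qquad(t\ge1,\ x\ge0).
\end{equation}

\textup{(iii)} The function $\Phi$ solves \eqref{selfsim}. Equivalently,
\begin{equation}\label{fix}
Z\stackrel{\CL}{=}\Theta^{\CS(s_*)}\bigl(B^{s_*}Z_1+(1-B)^{s_*}Z_2\bigr),
\end{equation}
where $\Theta$ is uniform on $(0,1)$, $Z_1,Z_2$ are copies of $Z$, and $\Theta,B,Z_1,Z_2$ are independent. For some $C_0>0$, $1-\Phi(x)\sim C_0x^{s_*}\log(1/x)$ as $x\downarrow0$.
\end{proposition}

For $a=1/2$ one has $s_*\approx2.41$ and $1/(2v)\approx3.89$. For $a=1$ one has $s_*=1+\sqrt2$ and $1/(2v)=(3+2\sqrt2)/2$. These values are not used in the proofs.

For $c\in\R$ set
\begin{equation}\label{kn}
k_n(c):=\Bigl\lfloor\frac n{2v}\Bigl(\log n-\Bigl(1+\frac3{2s_*}\Bigr)\log\log n+c\Bigr)\Bigr\rfloor.
\end{equation}
Let $d_n(w,k)$ be the total variation distance between $\pi_n$ and the law after $k$ steps of the exchange chain started from $w$. Let $d_n^{\mathrm{Kac}}(x,k)$ be the distance between the uniform law on the sphere and the law after $k$ steps of Kac's walk started from $x$.

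\begin{theorem}\label{T1}
For every $a>0$ and every $c\in\R$,
\[
\lim_{n\to\infty}\ \sup_{w\in\Delta_n}\Bigl|d_n(w,k_n(c))-\Bigl(1-\prod_{j=1}^n\Phi(e^{-c}w_j)\Bigr)\Bigr|=0.
\]
With $a=1/2$ and $w_j=x_j^2$, the same holds for $d_n^{\mathrm{Kac}}(x,k_n(c))$, uniformly over the sphere.
\end{theorem}

Let $\mathcal W$ be the set of sequences $w_1\ge w_2\ge\dots\ge0$ with $\sum_jw_j\le1$, and define
\begin{equation}\label{defPsi}
\Psi(c):=1-\inf_{w\in\mathcal W}\prod_{j\ge1}\Phi(e^{-c}w_j).
\end{equation}

\begin{theorem}\label{T2}
Consider the exchange chain with any $a>0$, or Kac's walk with $a=1/2$.

\textup{(i)} For every $c\in\R$, the supremum over all starting points of the distance to equilibrium after $k_n(c)$ steps converges to $\Psi(c)$.

\textup{(ii)} The function $\Psi$ is a continuous, strictly decreasing bijection from $\R$ onto $(0,1)$. Hence there is a cutoff with window of exact order $n$, and for every $\varepsilon\in(0,1)$,
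\[
k_{\mathrm{mix}}(\varepsilon)=\frac n{2v}\Bigl(\log n-\Bigl(1+\frac3{2s_*}\Bigr)\log\log n+\Psi^{-1}(\varepsilon)+o(1)\Bigr).
\]

\textup{(iii)} For all large $c$ one has $\Psi(c)=1-\Phi(e^{-c})$. In particular, $\Psi(c)\sim C_0\,c\,e^{-s_*c}$ as $c\to+\infty$.
\end{theorem}

By (iii), coordinate vectors are asymptotically the worst starting points when $\varepsilon$ is small. We do not decide whether they attain the infimum in \eqref{defPsi} for every $c$.

\subsection{Comparison with previous results}

The order of the spectral gap of Kac's walk was found by Janvresse \cite{Jan}, and its exact value is computed in \cite{CCL}. The gap does not control the total variation distance from a point, because the law of the walk always has a singular part. Jiang \cite{Jiang} gave a polynomial bound on the mixing time, and Pillai and Smith \cite{PS} placed it between $\frac12n\log n$ and $200\,n\log n$. For $a=1$, the order $n\log n$ was conjectured by Aldous and proved by Smith \cite{Smith}.

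The closest result is that of Jain and Mizgerd \cite{JM}. They prove that Kac's walk started from a coordinate vector has a cutoff at about $3.89\,n\log n$ steps, with a constant determined by the speed of a branching random walk. The constant $1/(2v)$ for $a=1/2$ and its interpretation are therefore due to them. Theorems~\ref{T1} and~\ref{T2} add arbitrary starting points, and thus the worst case. They also add the $\log\log n$ term, the window, the profile and all values of $a$. No result of \cite{JM} is used here.

Comparisons with a fragmentation appear in \cite{CDSZ} for repeated averages, and in \cite{CQS}, where cutoff in a Wasserstein distance is proved for mean-field exchange models. Those results depend on the typical fragment, whereas total variation depends on the largest one.

The theorems of \cite{BL} give nondegenerate limits in the range where $\mu$ decreases. The minimum point of $\mu$ and the range beyond it were treated in \cite{BBM,BKM} by means of branching random walks. Proposition~\ref{Pself}(ii)--(iii) is of this kind, and is a direct consequence of \cite{Aid,DL}.

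Three further ingredients are borrowed. The contraction in Proposition~\ref{Pl2} is that of the proportional coupling of \cite{Smith,PS}. Proposition~\ref{Phidden} is a matrix form of the hidden temperature representation of \cite{DFG}; see also \cite{GRT}. The second moment method in Proposition~\ref{Pmix} is standard for sparse mixtures, and permanents are used for permutation mixtures in \cite{HN}. The main new steps are Propositions~\ref{Pdual} and~\ref{Pfreeze}.

\section{Weighted random trees and probabilistic representations}\label{Srep}

\subsection{The kinetic equation}

Start with a single leaf of weight one. Each leaf, independently and at rate one, is replaced by two leaves which receive the fractions $B$ and $1-B$ of its weight, with a fresh copy of $B$ each time. Let $\CL_t$ be the set of leaves at time $t$, and let $(\beta_u)_{u\in\CL_t}$ be their weights. The weights add up to one, and
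\[
M_t:=\max_{u\in\CL_t}\beta_u
\]
is nonincreasing. The next statement is a version of Propositions~3.2 and~4.1 of \cite{BL} in which the initial datum need not be a characteristic function.

\begin{proposition}\label{Ptree}
Let $F_0:\R\to[0,1]$ be measurable. The unique $[0,1]$-valued solution of \eqref{kin} is
\[
F_t(x)=\E\Bigl[\prod_{u\in\CL_t}F_0(\beta_ux)\Bigr],
\]
and it is twice continuously differentiable in $t$. Moreover, $\E\sum_{u\in\CL_t}\beta_u^s=e^{t\CS(s)}$ for $s\ge1$.
\end{proposition}

In particular, $F_t^*(x)=P\{xM_t\le1\}$.

\subsection{The exchange chain}

The rule \eqref{rule} is linear. The chain after $k$ steps is therefore $K_kw$, where $K_k$ is a product of $k$ independent nonnegative random matrices whose columns add up to one. We let $K_k$ act on all of $\R^n$, and $\|\cdot\|$ denotes the Euclidean norm. Each step involves a given coordinate with probability
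\[
h:=2/n,
\]
so that $k$ steps correspond to the time $kh$ of the tree.

\begin{proposition}\label{Pl2}
Let $z\in\R^n$ with $\sum_iz_i=0$. Then $(e^{\gamma kh}\|K_kz\|^2)_{k\ge0}$ is a supermartingale. For every $J\subset\{1,\dots,n\}$,
\[
\E\sum_{i\in J}(K_kz)_i^2\le\|z\|^2e^{-\gamma kh}\bigl(e^{-kh/4}+4|J|/n\bigr).
\]
\end{proposition}

Products and quotients of vectors are taken coordinatewise. We put $\one=(1,\dots,1)$ and $\CN(y):=y/\sum_iy_i$. Let $\Gamma$ be the gamma law with shape $a$ and scale $1$. Take $\zeta^0$ with law $\Gamma^{\otimes n}$, independent of the matrices, so that $p^0:=\CN(\zeta^0)$ has law $\pi_n$. For a given $k$, write
\[
K:=K_k,\qquad\zeta:=K\zeta^0,\qquad p:=Kp^0=\CN(\zeta).
\]

\begin{proposition}\label{Phidden}
The vector $\zeta$ has law $\Gamma^{\otimes n}$. There is a nonnegative random matrix $H$, independent of $\zeta$, whose columns add up to $n$ and such that
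\begin{equation}\label{KH}
K_{ij}=\frac{p_iH_{ij}}{1+\delta_j},\qquad\text{where }\ \delta_j:=\sum_lp_l(H_{lj}-1).
\end{equation}
The law of $H$ is invariant when the same permutation is applied to rows and columns.
\end{proposition}

We denote the $j$th columns of $K$ and $H$ by $K^j$ and $H^j$.

\section{Limit theorems in the cutoff window}\label{Slim}

Fix $c\in\R$ and an arbitrary sequence of starting points $w=w^{(n)}\in\Delta_n$. Put $k=k_n(c)$ and $t=kh$. Proposition~\ref{Pself}(i) and \eqref{kn} give
\begin{equation}\label{Lambda}
\Lambda:=n^2e^{-\gamma t}\le n^{2/17+o(1)}=o(n^{1/8}),\qquad
\frac{an}{\log n}\,m(t)\to e^{-c}.
\end{equation}
Limits are taken as $n\to\infty$, and ``w.h.p.'' means with probability tending to one. Define
\[
D:=n(Kw-p),\qquad\theta:=Hw,\qquad\bar\zeta:=\frac1n\sum_i\zeta_i,\qquad\Pi(y):=\prod_j\Phi(y_j).
\]

The plan is as follows. The vector $D$ measures the excess of the chain over a stationary copy. We show that its largest coordinates behave like the largest weights of independent trees. At equilibrium the largest coordinate of $np$ is about $a^{-1}\log n$, so any excess above this level can be detected. We then replace $Kw$ by the scale mixture $\CN(\theta\zeta)$, and show that smaller excesses cannot be detected.

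\subsection{Comparison with the kinetic equation}

\begin{proposition}\label{Pdual}
Fix $\rho,L>0$. Let $g\in C^2(\R)$ be nonnegative, with $g=0$ on $[-\rho,\rho]$ and $|g''|\le L$. Let $F$ solve \eqref{kin} with $F_0=e^{-g}$. If $\sum_iz_i=0$ and $\|z\|\le2n$, then for large $n$
\[
\Bigl|\E\prod_{i=1}^nF_0\bigl((Kz)_i\bigr)-\prod_{i=1}^nF_t(z_i)\Bigr|\le Cn^{-1/8}\log n,
\]
where $C$ depends on $g$ only through $\rho$ and $L$.
\end{proposition}

\begin{proposition}\label{Pext}
For all $x,\varepsilon,\eta>0$:

\textup{(i)} $P\{a\max_iD_i\le x\log n\}=\Pi(e^{-c}w/x)+o(1)$;

\textup{(ii)} w.h.p.\ $\min_iD_i\ge-\varepsilon$;

\textup{(iii)} w.h.p.\ $\#\{i:D_i>\varepsilon\}\le n^\eta$.
\end{proposition}

\subsection{Approximation by a scale mixture}

Note that $\theta$ is independent of $\zeta$ and that $\sum_i\theta_i=n$.

\begin{proposition}\label{Ptheta}
\textup{(i)} For all $j$, $\E\|H^j-\one\|^2\le C\Lambda$ and $\E\delta_j^2\le C\Lambda/n^2$.

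\textup{(ii)} $\|\zeta(\theta-\one)-\bar\zeta D\|\to0$ in probability.

\textup{(iii)} For every $\eta>0$, w.h.p.
\[
\min_i\theta_i\ge1/2,\qquad\|\theta-\one\|^2\le n^{1/8},\qquad\#\{i:\theta_i>3/2\}\le n^\eta.
\]

\textup{(iv)} Let $J\subset\{1,\dots,n\}$ and $w'\in\Delta_n$ be deterministic, with $|J|\le n^{1/2}$ and $\|w-w'\|^2\le n^{-1/2}$. Then $\sum_{i\in J}(\theta_i-1)^2\to0$ and $\|\theta-Hw'\|\to0$ in probability.
\end{proposition}

If $w$ is a vertex of the simplex, \eqref{KH} says that $Kw=\CN(\theta\zeta)$. For other starting points this identity fails, but it remains true asymptotically in law.

\begin{proposition}\label{Pfreeze}
One has $\dtv(Kw,\CN(\theta\zeta))\to0$.
\end{proposition}

The last statement concerns deterministic scales placed in random order.

\begin{proposition}\label{Pmix}
Fix $\eta\in(0,1/4)$. Let $n/2\le N\le n$, let $\vartheta\in[1/2,\infty)^N$, and set $I:=\{i:\vartheta_i>3/2\}$. Assume that
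\[
\|\vartheta-\one\|^2\le n^{1/8},\qquad\Bigl|\sum_i(\vartheta_i-1)\Bigr|\le n^{1/4},\qquad|I|\le n^{\eta/4}.
\]
Let $\xi$ have law $\Gamma^{\otimes N}$, and let $\xi'$ be obtained from $\vartheta\xi$ by an independent uniform permutation of the coordinates. Then, uniformly in $N$ and $\vartheta$,
\[
\dtv(\xi',\xi)\le P\{\vartheta_i\xi_i>(1-\eta)\log n\text{ for some }i\in I\}+o(1).
\]
\end{proposition}

\section{Proofs}\label{Sproofs}

\subsection{Proofs of Section \ref{Srep} and of Proposition \ref{Pself}}

\begin{proof}[Proof of Proposition~\ref{Ptree}]
Conditioning on the first split shows that the expected product satisfies
\[
F_t=e^{-t}F_0+\int_0^te^{-(t-r)}\hat Q(F_r)\,dr.
\]
It is therefore continuous in $t$. By dominated convergence it is then $C^1$, solves \eqref{kin}, and is $C^2$. Uniqueness follows from Gronwall's lemma, since $\hat Q$ is $2$-Lipschitz for the supremum norm on $[0,1]$-valued functions. In the same way, $y(t)=\E\sum_u\beta_u^s\le1$ satisfies $y(t)=e^{-t}+(1+\CS(s))\int_0^te^{-(t-r)}y(r)\,dr$, whence $y(t)=e^{t\CS(s)}$.
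\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pl2}]
The transition operator of $(K_kz)_{k\ge0}$ is $\mathrm{Id}+h\CG$, where
\begin{equation}\label{gen}
\CG f(z)=\frac1{n-1}\sum_{i<j}\bigl(\E f(z^{ij})-f(z)\bigr)
\end{equation}
and $z^{ij}$ is the result of applying \eqref{rule} to the pair $(i,j)$. Let $b=\E B^2=(1-\gamma)/2$. The condition $\sum_iz_i=0$ is preserved by the chain, and under it $\sum_{j\ne i}(z_i+z_j)^2=(n-4)z_i^2+\|z\|^2$. Hence
\[
\CG z_i^2=-(1-b)z_i^2+\frac b{n-1}\bigl(\|z\|^2-3z_i^2\bigr).
\]
Summing over $i$ gives $\CG\|z\|^2\le(2b-1)\|z\|^2=-\gamma\|z\|^2$, which proves the first claim.

Let $y_k=\E\sum_{i\in J}(K_kz)_i^2$. Since $1-b\ge\gamma+1/4$ and $b/(n-1)\le1/n$,
\[
y_{k+1}\le(1-\gamma h-h/4)y_k+h\frac{|J|}n(1-\gamma h)^k\|z\|^2.
\]
By induction, $y_k\le\|z\|^2[(1-\gamma h-h/4)^k+4(|J|/n)(1-\gamma h)^k]$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Phidden}]
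Set $\tilde K_{ij}=K_{ij}\zeta^0_j/\zeta_i$. We show by induction on $k$ that, given the sequence of selected pairs, $\zeta$ has law $\Gamma^{\otimes n}$ and is independent of $\tilde K$. For $k=0$ the matrix $\tilde K$ is the identity.

Suppose that the next step acts on $(i,j)$ with the variable $B$, and let $B'=\zeta_i/(\zeta_i+\zeta_j)$. Rows $i$ and $j$ of $\tilde K$ are then both replaced by $B'\tilde K_{i\cdot}+(1-B')\tilde K_{j\cdot}$. So the new matrix is a function of $(\tilde K,B')$, while the new vector is a function of $(B,\zeta_i+\zeta_j,(\zeta_l)_{l\ne i,j})$. These two families are independent, because $B'$ is independent of $\zeta_i+\zeta_j$. Since $B$ has the law of $B'$, the new vector again has law $\Gamma^{\otimes n}$. This completes the induction.

The conditional law of $\zeta$ does not depend on the selected pairs, so $\zeta$ and $\tilde K$ are also independent unconditionally. Put $H_{ij}=n\tilde K_{ij}/\sum_l\tilde K_{lj}$. The column $K^j$ is proportional to $pH^j$ and has sum one, which is \eqref{KH}. Finally, the construction is invariant in law under relabelling of the coordinates.
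\end{proof}

We need the following two known results, which we state under stronger assumptions than in their sources.

\begin{proposition}[{\cite[Theorem 1.1 and Section 3]{Aid}}]\label{PAid}
Consider a supercritical branching random walk which never dies out. Assume that the positions $(V_u)$ of the first generation are nonlattice, that $\sum_u(1+V_u^+)e^{-V_u}$ is bounded, and that
\[
\E\sum_ue^{-V_u}=1,\qquad\E\sum_uV_ue^{-V_u}=0,\qquad\E\sum_uV_u^2e^{-V_u}<\infty.
\]
Let $V_l^*$ be the minimal position in generation $l$. There is a random variable $Z'$ with values in $(0,\infty)$, a constant multiple of the limit of the derivative martingale, such that
\[
\lim_{l\to\infty}P\{V_l^*\ge\tfrac32\log l+y\}=\E\exp(-e^yZ')\qquad(y\in\R).
\]
Moreover, $P\{V_l^*<\frac32\log l-y\}\le C(1+y)e^{-y}$ for all $l\ge1$ and $y\ge0$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 2.18]{DL}}]\label{PDL}
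Let $T_1,T_2$ be positive random variables, each with a density. Assume that $q\mapsto\E[T_1^q+T_2^q]$ is finite near $q=1$, with value $1$ and derivative $0$ at $q=1$. Let $Z>0$ have the law of $T_1Z_1+T_2Z_2$, where $Z_1,Z_2$ are independent copies of $Z$, independent of $(T_1,T_2)$. Then $(1-\E e^{-yZ})/(y\log(1/y))$ has a positive finite limit as $y\downarrow0$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{Pself}]
(i) The function $s^2\mu'(s)=s\CS'(s)-\CS(s)$ is strictly increasing, and $\mu(2)=\mu(3)=-\gamma/2$ by \eqref{S23}. Thus $\mu$ has a unique minimum point $s_*\in(2,3)$, with $v>\gamma/2$ and $\CS'(s_*)=-v$. Since $x\log^2x\le(1-x)^2$ on $(0,1]$, for $s\ge2$ we have
\[
\CS''(s)\le\E[B(1-B)^2+(1-B)B^2]=\gamma/2.
\]
The function $-\CS(s)-\gamma s/2$ vanishes at $2$ and $3$, so it is at most $\gamma/16$ on $[2,3]$. Evaluating at $s_*$ and dividing by $s_*>2$ gives $v\le\gamma/2+\gamma/32$.

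(ii) Fix an integer $q\ge1$. At the times $t=l/q$, the positions $V_u=-s_*(\log\beta_u+vt)$, $u\in\CL_t$, form a branching random walk. It is supercritical and nonlattice, and it never dies out. In the first generation, for $\lambda$ near $1$,
\[
\E\sum_ue^{-\lambda V_u}=\exp\bigl((\CS(\lambda s_*)+\lambda s_*v)/q\bigr).
\]
This has value $1$ and derivative $0$ at $\lambda=1$. Since $\sum_u\beta_u=1$ and $s_*>2$, both $\sum_ue^{-V_u}$ and $\sum_uV_u^+e^{-V_u}\le\sum_ue^{-V_u/2}$ are bounded. So Proposition~\ref{PAid} applies.

For $x>0$, the event $\{xM_t\le m(t)\}$ is $\{V_l^*\ge\frac32\log l+y\}$ with $e^y=(ax)^{s_*}(v/q)^{3/2}$. This gives pointwise convergence in \eqref{defPhi} along $q^{-1}\mathbb N$. The limit $\Phi$ does not depend on $q$, since it is also the limit along the integers. As $M_t$ is monotone, all limit points of $F_t^*(x/m(t))$ for real $t\to\infty$ lie between $\Phi(xe^{v/q})$ and $\Phi(xe^{-v/q})$. Letting $q\to\infty$ proves \eqref{defPhi}. The convergence is uniform, because the functions are monotone in $x$ and $\Phi$ is continuous and vanishes at infinity.

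The last bound in Proposition~\ref{PAid} with $q=1$, together with $M_t\le M_{\lfloor t\rfloor}$, bounds the left side of \eqref{tail} by $C(1+|\log x|)x^{s_*}$ for small $x$. Since $s_*>2$, \eqref{tail} follows.

(iii) Conditioning on the first split gives
\[
F_t^*(x/m(t))=O(e^{-t})+\int_0^te^{-r}\hat Q(F^*_{t-r})(x/m(t))\,dr.
\]
Since $m(t-r)/m(t)\to e^{vr}$, dominated convergence yields \eqref{selfsim}, with $\tau=e^{-r}$. This is \eqref{fix} written for Laplace transforms. The weights in \eqref{fix} satisfy
\[
\E[T_1^q+T_2^q]=\frac{1+\CS(qs_*)}{1+q\CS(s_*)}
\]
for real $q$ near $1$. Proposition~\ref{PDL} therefore applies and gives the last claim.
\end{proof}

\subsection{Proofs of Section \ref{Slim}}

We use the following standard facts about gamma and Dirichlet vectors. First, $\bar\zeta\to a$ in probability, and for every $\eta>0$, w.h.p.\ $\max_i\zeta_i\le(1+\eta)\log n$. Second,
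\begin{equation}\label{dir}
\E\|p\|^2=\frac{a+1}{na+1},\qquad
\E\Bigl(\sum_ip_ix_i\Bigr)^2=\frac{\|x\|^2}{n(na+1)}\quad\text{if }\sum_ix_i=0.
\end{equation}
The same facts hold for $\zeta^0$ and $p^0$.

\begin{proof}[Proof of Proposition~\ref{Pdual}]
\emph{Step 1: estimates from the tree.}
Since $g\ge0$ and $|g''|\le L$, Taylor's formula gives $g'^2\le2Lg$. Since $g$ vanishes on $[-\rho,\rho]$, it follows that $|g''(x)|\le C|x|$ and $g'(x)^2\le C|x|g(x)$.

For a finite family of positive weights $\beta_u$, put $G(x)=\sum_ug(\beta_ux)$, $\phi=e^{-G}$ and $W=\sum_u\beta_u^3$. Then $|G''(x)|\le CW|x|$, and $G'(x)^2\le CW|x|G(x)$ by the Cauchy--Schwarz inequality. Hence
\[
|\phi''(x)|\le CW|x|(1+G(x))e^{-G(x)}\le CW|x|.
\]
Since $\phi(0)=1$ and $\phi'(0)=0$, we obtain
\[
1-\phi(x)\le CW|x|^3,\qquad|\phi(x+y)-\phi(x)-\phi(y)+1|\le CW|xy|(|x|+|y|).
\]

By Proposition~\ref{Ptree}, both $F_r$ and $\hat Q(F_r)$ are expectations of such functions $\phi$, with $\E W\le e^{r\CS(3)}=e^{-3\gamma r/2}$. Write $f=1-F_r$, $q=1-\hat Q(F_r)$ and $L_r=Ce^{-3\gamma r/2}$. Then
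\begin{equation}\label{fq}
\begin{gathered}
0\le f(x),q(x)\le\min(1,L_r|x|^3),\\
|q(x+y)-q(x)-q(y)|\le L_r|xy|(|x|+|y|).
\end{gathered}
\end{equation}
Now $\partial_rF_r=f-q$, and $\min(1,y)\le y^{2/3}$ for $y\ge0$. This bounds the first time derivative, and differentiating \eqref{kin} then bounds the second:
\begin{equation}\label{dt}
|\partial_rF_r(x)|+|\partial_r^2F_r(x)|\le Ce^{-\gamma r}x^2.
\end{equation}

\emph{Step 2: one step of the chain.}
Let $U_r(z)=\prod_iF_r(z_i)$. By \eqref{kin} and \eqref{gen},
\[
(\CG-\partial_r)U_r(z)=\frac1{n-1}\sum_{i<j}R(z_i,z_j)\prod_{l\ne i,j}F_r(z_l),
\]
where
\begin{align*}
R(x,y)&=\hat Q(F_r)(x+y)-\hat Q(F_r)(x)F_r(y)-F_r(x)\hat Q(F_r)(y)+F_r(x)F_r(y)\\
&=q(x)+q(y)-q(x+y)-q(x)f(y)-f(x)q(y)+f(x)f(y).
\end{align*}
By \eqref{fq}, each of the last three products is at most $L_r\min(|x|,|y|)^3$. Thus $|R(x,y)|\le4L_r|xy|(|x|+|y|)$. Also
\[
\sum_{i<j}|z_iz_j|(|z_i|+|z_j|)\le\|z\|^2\sum_i|z_i|\le n^{1/2}\|z\|^3.
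\]
With $X=e^{-\gamma r/2}\|z\|$, it follows that $|(\CG-\partial_r)U_r(z)|\le Cn^{-1/2}X^3$. By \eqref{dt}, the second time derivative of $U(z)$ is bounded by $C(X^2+X^4)$ on $[r,r+h]$. Therefore
\begin{equation}\label{onestep}
|(\mathrm{Id}+h\CG)U_r(z)-U_{r+h}(z)|\le Ch\bigl(n^{-1/2}X^3+hX^2+hX^4\bigr).
\end{equation}

\emph{Step 3: summation.}
Let $\tau$ be the first $l$ such that $e^{\gamma lh}\|K_lz\|^2>n^{17/8}$. By Proposition~\ref{Pl2} and the maximal inequality, $P\{\tau<\infty\}\le4n^{-1/8}$.

For $l<\min(k,\tau)$, apply \eqref{onestep} at the point $K_lz$, with $r=t-(l+1)h$. Here $X^2\le Cn^{1/8}\Lambda\le Cn^{1/4}$ by \eqref{Lambda}. So, before time $\tau$, the conditional mean of each increment of the $[0,1]$-valued process $U_{t-lh}(K_lz)$ is at most $Chn^{-1/8}$ in absolute value. Summing over $l$,
\[
|\E U_0(Kz)-U_t(z)|\le Ctn^{-1/8}+4n^{-1/8}.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lprod}
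Fix $R<\infty$ and consider the set of nonnegative sequences $y$ with $\sum_jy_j\le R$. On this set $\Pi$ is positive and uniformly continuous for the supremum norm, and $\prod_jF_r^*(y_j/m(r))\to\Pi(y)$ uniformly as $r\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{tail}, $1-\Phi(x)\le Cx^2$. Since $\Phi>0$, this gives positivity.

Products of numbers in $[0,1]$ differ by at most the sum of the differences of their factors. Let $\omega$ be the modulus of continuity of $\Phi$, and let $\varepsilon>0$. At most $2R/\varepsilon$ indices satisfy $\max(y_j,y'_j)>\varepsilon$. Using the quadratic bound for the other indices, we get
\[
|\Pi(y)-\Pi(y')|\le(2R/\varepsilon)\,\omega(\|y-y'\|_\infty)+CR\varepsilon.
\]
This proves uniform continuity. The same splitting, with \eqref{defPhi} and \eqref{tail}, proves the last claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pext}]
In each part we apply Proposition~\ref{Pdual} conditionally on $p^0$.

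(i) Take $z=(an/\log n)(w-p^0)$, so that $Kz=aD/\log n$. Let $0<x_1<x_2$ and $A>0$. Choose a smooth $g\ge0$ which vanishes on $(-\infty,x_1]$ and equals $A$ on $[x_2,\infty)$. For any finite family $(y_l)$,
\begin{equation}\label{sandwich}
\I\{\max_ly_l\le x_1\}\le\prod_le^{-g(y_l)}\le\I\{\max_ly_l\le x_2\}+e^{-A}.
\end{equation}
Apply this to the coordinates of $Kz$. Apply it also to the family $(z_j\beta^{(j)}_u)_{j,u}$ built from $n$ independent trees at time $t$. For the second family, the middle term of \eqref{sandwich} has expectation $\prod_jF_t(z_j)$. The probability that its maximum is at most $x$ equals
\[
\prod_jF_t^*(z_j^+/x)=\Pi(e^{-c}w/x)+o(1)\quad\text{in probability},
\]
by \eqref{Lambda}, Lemma~\ref{Lprod} and $\max_jp_j^0\to0$. Proposition~\ref{Pdual} now gives
\begin{align*}
P\{a\max_iD_i\le x_1\log n\}&\le\Pi(e^{-c}w/x_2)+e^{-A}+o(1),\\
P\{a\max_iD_i\le x_2\log n\}&\ge\Pi(e^{-c}w/x_1)-e^{-A}-o(1).
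\end{align*}
Let $A\to\infty$. Then take $x_1=x$, $x_2\downarrow x$ in the first line and $x_2=x$, $x_1\uparrow x$ in the second, using Lemma~\ref{Lprod}.

(ii) Take $z=n(w-p^0)$, so that $Kz=D$. Choose a smooth $g$ with values in $[0,1]$, equal to $1$ on $(-\infty,-\varepsilon]$ and to $0$ on $[-\varepsilon/2,\infty)$. Then
\[
1-F_t(x)\le\E\sum_ug(\beta_ux)\le C(x^-)^2e^{-\gamma t}.
\]
Hence $1-\prod_jF_t(z_j)\le C\Lambda\|p^0\|^2$, whose mean tends to zero by \eqref{dir}. Thus $\E\exp(-\sum_ig(D_i))\to1$, which implies (ii).

(iii) Keep the same $z$ and take $g=n^{-\eta}g_0$, where $g_0$ is smooth with values in $[0,1]$, equal to $0$ on $(-\infty,\varepsilon/2]$ and to $1$ on $[\varepsilon,\infty)$. Now $1-F_t(x)\le Cn^{-\eta}(x^+)^{s_*}e^{-s_*vt}$. Since $ne^{-vt}$ is bounded by a power of $\log n$,
\[
1-\prod_jF_t(z_j)\le Cn^{-\eta}(ne^{-vt})^{s_*}\to0.
\]
Thus $\E\exp(-n^{-\eta}\#\{i:D_i>\varepsilon\})\to1$, which implies (iii).
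\end{proof}

\begin{proof}[Proof of Proposition~\ref{Ptheta}]
(i) We have $K^j-p=K(e_j-p^0)$, where $e_j$ is the $j$th coordinate vector. So Proposition~\ref{Pl2} gives
\begin{equation}\label{col}
\E\|K^j-p\|^2\le2\Lambda/n^2.
\end{equation}
Condition on $H$ and write $y=H^j$. By \eqref{KH},
\[
K_{ij}-p_i=\frac{\zeta_i(y_i-1-\delta_j)}{\sum_r\zeta_ry_r}.
\]
The denominator has mean $an$. Let $c_0=\frac12P\{\zeta_1\ge1\}^2$. For $i\ne l$, Markov's inequality shows that the event
\[
\Bigl\{\zeta_i\ge1,\ \zeta_l\ge1,\ \sum_r\zeta_ry_r\le an/c_0\Bigr\}
\]
has probability at least $c_0$. On this event, $(y_i-y_l)^2\le Cn^2[(K_{ij}-p_i)^2+(K_{lj}-p_l)^2]$. Consequently
\[
(y_i-y_l)^2\le Cn^2\,\E\bigl[(K_{ij}-p_i)^2+(K_{lj}-p_l)^2\bigm|H\bigr].
\]
Sum over $i$ and $l$, and use $\sum_{i,l}(y_i-y_l)^2=2n\|y-\one\|^2$ and \eqref{col}. This proves the first bound. The second follows from it by \eqref{dir}.

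(ii) By \eqref{KH}, $p\theta-Kw=\sum_jw_j\delta_jK^j$. By \eqref{dir} and \eqref{col}, $\E\|K^j\|^2\le C/n$. So (i) and the Cauchy--Schwarz inequality give
\[
n\,\E\|p\theta-Kw\|\le C(\Lambda/n)^{1/2}\to0.
\]
It remains to note that $\zeta(\theta-\one)-\bar\zeta D=\bar\zeta\,n(p\theta-Kw)$.

(iii) By convexity $\E\|\theta-\one\|^2\le C\Lambda$, which gives the middle bound. Choose $\rho>0$ such that $P\{\zeta_1<\rho\}=1/4$. If $(x_i)$ is a nonnegative random vector independent of $\zeta$, then by Markov's inequality $\sum_ix_i\I\{\zeta_i<\rho\}\le\frac12\sum_ix_i$ with conditional probability at least $1/2$. Hence, for $y\ge0$,
\begin{equation}\label{transfer}
P\Bigl\{\sum_ix_i>y\Bigr\}\le2P\Bigl\{\sum_ix_i\I\{\zeta_i\ge\rho\}>y/2\Bigr\}.
\end{equation}
By (ii), w.h.p.\ the following holds for all $i$ with $\zeta_i\ge\rho$: if $\theta_i<1/2$ then $D_i<-\rho/(8a)$, and if $\theta_i>3/2$ then $D_i>\rho/(8a)$. Apply \eqref{transfer} with $x_i=\I\{\theta_i<1/2\}$ and $y=0$, and then with $x_i=\I\{\theta_i>3/2\}$ and $y=n^\eta$. The two remaining bounds follow from Proposition~\ref{Pext}(ii)--(iii), the latter used with $\eta/2$.

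(iv) Let $D'=n(Kw'-p)$. Note that $e^{-t/4}\le e^{-\gamma t/2}=\Lambda^{1/2}/n$. Proposition~\ref{Pl2} gives
\[
\E\sum_{i\in J}D_i^2\le2\Lambda\bigl(\Lambda^{1/2}/n+4n^{-1/2}\bigr)\to0,\qquad
\E\|D-D'\|^2\le\Lambda n^{-1/2}\to0.
\]
By (ii), applied to $w$ and to $w'$, both $\sum_{i\in J}\zeta_i^2(\theta_i-1)^2$ and $\|\zeta(\theta-Hw')\|^2$ tend to zero in probability. Inequality \eqref{transfer} removes the factors $\zeta_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pfreeze}]
By Proposition~\ref{Ptheta} and \eqref{Lambda}, w.h.p.\ the following event $\mathcal E$ occurs:
\begin{gather*}
\min_i\theta_i\ge\tfrac12,\qquad\max_j|\delta_j|\le\tfrac12,\qquad\max_inp_i\le(2/a)\log n,\\
\sum_jw_j\|H^j-\one\|^2\le n^{1/8},\qquad\sum_jw_j\delta_j^2\le n^{-15/8}.
\end{gather*}
Fix $H$ with $\min_i\theta_i\ge1/2$. Then $Y:=Kw$ is a function of $p$, by \eqref{KH}. We compare its density on $\mathcal E$ with the density of $\CN(\theta\zeta)=\CN(\theta p)$.

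\emph{Step 1: two estimates on $\mathcal E$.}
Put
\[
r_j=\frac1{1+\delta_j},\qquad\bar r=\sum_jw_jr_j,\qquad
\rho_i=\frac{Y_i}{p_i\theta_i}=\frac1{\theta_i}\sum_jw_jH_{ij}r_j.
\]
All these numbers lie in $[2/3,2]$. Since $\sum_jw_j(r_j-\bar r)=0$,
\[
\rho_i-\bar r=\frac1{\theta_i}\sum_jw_j(H_{ij}-1)(r_j-\bar r).
\]
Moreover, $\sum_jw_j(r_j-\bar r)^2\le\sum_jw_j(r_j-1)^2\le4n^{-15/8}$. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{rho}
\sum_i|\rho_i-\bar r|\le2n^{1/2}\sum_jw_j\|H^j-\one\|\,|r_j-\bar r|\le4n^{-3/8}.
\end{equation}
Next, $Y_i\ge p_i/3$ and $K_{ij}-p_i=p_ir_j(H_{ij}-1-\delta_j)$. Also, $Y_i$ is the $w$-mean of $(K_{ij})_j$, and $\delta_j$ is the $p$-mean of $(H_{ij}-1)_i$. Bounding variances by second moments, we get
\begin{equation}\label{chi}
\begin{split}
\chi:=\sum_{i,j}w_j\frac{(K_{ij}-Y_i)^2}{Y_i}
&\le3\sum_{i,j}w_j\frac{(K_{ij}-p_i)^2}{p_i}\\
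&\le12\sum_{i,j}w_jp_i(H_{ij}-1)^2\le Cn^{-7/8}\log n.
\end{split}
\end{equation}

\emph{Step 2: change of variables.}
Write $p=\CN(e^{u_1},\dots,e^{u_n})$ with $u_n=0$, and regard $u$ as a point of $\R^{n-1}$. In matrix expressions and densities we keep only the first $n-1$ coordinates of vectors, while sums and products still run up to $n$.

For $y$ in the open simplex let $\Sigma_y=\mathrm{diag}(y)-yy^{T}$. Then $\det\Sigma_y=\prod_iy_i$, and $x^T\Sigma_y^{-1}x=\sum_ix_i^2/y_i$ whenever $\sum_ix_i=0$. The Jacobian matrix of $u\mapsto p$ is $\Sigma_p$. So $u$ has density $c_n\prod_ip_i^a$, where $c_n$ is the normalizing constant of $\pi_n$.

By \eqref{KH}, $Y=\nabla\psi(u)$ for the convex function
\[
\psi(u)=\sum_jw_j\log\sum_iH_{ij}e^{u_i},
\]
whose Hessian is
\[
\nabla^2\psi=\Sigma_Y-\sum_jw_j(K^j-Y)(K^j-Y)^T.
\]
Thus $\Sigma_Y^{-1/2}\,\nabla^2\psi\,\Sigma_Y^{-1/2}$ is the identity minus a positive semidefinite matrix of trace $\chi$. On $\mathcal E$, for large $n$, the Hessian is therefore positive definite, and
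\[
\det\nabla^2\psi\ge(1-\chi)\prod_iY_i.
\]
If a convex function has the same gradient at two points, it is affine on the segment between them. Hence $\nabla\psi$ is injective, and a diffeomorphism onto its image, on the open set where the Hessian is positive definite. The measure $P\{Y\in\cdot\,,\mathcal E\mid H\}$ thus has a density, which is carried by the points $Y(p)$ with $p$ satisfying $\mathcal E$. At such a point it is at most
\begin{equation}\label{dens1}
\frac{c_n\prod_ip_i^a}{(1-\chi)\prod_iY_i}.
\end{equation}

\emph{Step 3: comparison.}
The map $p\mapsto\CN(\theta p)$ is a translation in the coordinates $u$. So the density of $\CN(\theta\zeta)$ at the same point $Y$ is
\begin{equation}\label{dens2}
\frac{c_n\prod_i(p_i')^a}{\prod_iY_i},\qquad\text{where }p'=\CN(Y/\theta)=\CN(p\rho).
\end{equation}
Set $x_i=\rho_i/\bar r-1$, so that $\sum_i|x_i|\le6n^{-3/8}$ by \eqref{rho}. The logarithm of the ratio of \eqref{dens1} to \eqref{dens2} equals
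\[
-\log(1-\chi)+an\log\Bigl(1+\sum_ip_ix_i\Bigr)-a\sum_i\log(1+x_i).
\]
By \eqref{chi} and the bound on $\max_inp_i$, this is at most $Cn^{-3/8}\log n$. Integrating over $H$, we obtain
\[
P\{Y\in A\}\le(1+o(1))P\{\CN(\theta\zeta)\in A\}+P(\mathcal E^c),
\]
uniformly over Borel sets $A$.
\end{proof}

In the next proof we use the inequality of Carlen, Lieb and Loss \cite{CLL} for permanents: for every real $N\times N$ matrix $A$,
\begin{equation}\label{perm}
\frac1{N!}\sum_\sigma\prod_{i=1}^NA_{i\sigma(i)}\le\prod_{i=1}^N\Bigl(\frac1N\sum_{j=1}^NA_{ij}^2\Bigr)^{1/2},
\end{equation}
where $\sigma$ runs over all permutations.

\begin{proof}[Proof of Proposition~\ref{Pmix}]
Write $x_i=\vartheta_i-1$. The density of $\vartheta_i\xi_i$ with respect to $\Gamma$ is $\ell_i(y)=\vartheta_i^{-a}e^{y(1-1/\vartheta_i)}$. We modify $\xi'$ in three steps.

First, for $i\in I$, replace $\vartheta_i\xi_i$ by a fresh sample from $\Gamma$ whenever it exceeds $(1-\eta)\log n$. The cost in total variation is at most the probability in the statement. The modified variables are independent. Their densities with respect to $\Gamma$ are bounded by $n^{1-\eta}+1$.

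Second, condition on the positions and the values of the variables indexed by $I$. The other $N'=N-|I|\ge n/4$ variables are in uniformly random order. Let $\ell$ be their joint density with respect to $\Gamma^{\otimes N'}$. For $i,j\notin I$ we have $|x_ix_j|\le1/4$, and a direct integration gives
\[
\int\ell_i\ell_j\,d\Gamma=(1-x_ix_j)^{-a}=:A_{ij}.
\]
So $\int\ell^2\,d\Gamma^{\otimes N'}$ is the left side of \eqref{perm} for this $N'\times N'$ matrix. Since $A_{ij}^2\le1+2ax_ix_j+Cx_i^2x_j^2$,
\[
\int\ell^2\,d\Gamma^{\otimes N'}\le\exp\Bigl(\frac a{N'}\Bigl(\sum_{i\notin I}x_i\Bigr)^2+\frac C{N'}\|x\|^4\Bigr).
\]
As $\sum_{i\in I}x_i\le2\|x\|^2\le2n^{1/8}$, the right side is $1+O(n^{-1/2})$. These $N'$ variables can therefore be replaced by independent samples from $\Gamma$, at a cost $O(n^{-1/4})$.

Third, replace the variables indexed by $I$ by samples from $\Gamma$, one at a time. At each stage, condition on the positions and the values of the other variables which remain to be replaced. The current variable, of density $f\le2n^{1-\eta}$, occupies a uniform position among $M\ge n/4$ positions, and the rest of these positions carry independent samples from $\Gamma$. The joint density with respect to $\Gamma^{\otimes M}$ is $M^{-1}\sum_{l=1}^Mf(y_l)$. Its variance is at most $M^{-1}\sup f\le8n^{-\eta}$. The total cost of this step is thus at most $3|I|n^{-\eta/2}\le3n^{-\eta/4}$.

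The resulting vector has law $\Gamma^{\otimes N}$.
\end{proof}

\subsection{Proofs of the theorems of Section \ref{Smain}}

\begin{proof}[Proof of Theorem~\ref{T1}]
It suffices to treat an arbitrary sequence $w=w^{(n)}$. We keep the notation of Section~\ref{Slim} and fix $\eta\in(0,1/4)$.

\emph{Lower bound.}
The set $\{y\in\Delta_n:an\max_iy_i>(1+\eta)\log n\}$ has $\pi_n$-measure $o(1)$. Since $n(Kw)_i\ge D_i$, Proposition~\ref{Pext}(i) gives
\begin{equation}\label{lower}
d_n(w,k)\ge1-\Pi\bigl(e^{-c}w/(1+\eta)\bigr)-o(1).
\end{equation}

\emph{Upper bound.}
Since $\CN(\zeta)$ has law $\pi_n$, Proposition~\ref{Pfreeze} gives
\[
d_n(w,k)\le\dtv(\theta\zeta,\zeta)+o(1).
\]
We next make the scales exchangeable. Let $J=\{j:w_j>n^{-1/2}\}$, so that $|J|\le n^{1/2}$. Let $w'$ agree with $w$ on $J$, and be equal on $J^c$ to the average of $w$ over $J^c$. Then
\[
\|w-w'\|^2\le\sum_{j\notin J}w_j^2\le n^{-1/2},\qquad\|w-w'\|_\infty\le n^{-1/2}.
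\]
Put $\theta'=Hw'$ and $D'=n(Kw'-p)$. All the results of Section~\ref{Slim} apply to $w'$. By Proposition~\ref{Phidden}, the vector $(\theta'_i)_{i\notin J}$ is exchangeable.

Let $\theta''$ be equal to $1$ on $J$ and to $\theta'$ on $J^c$. By Proposition~\ref{Ptheta}(iii)--(iv), $\|\theta-\theta''\|\to0$ in probability, and w.h.p.\ all coordinates of $\theta$ and $\theta''$ are at least $1/2$. Given $H$, the relative entropy of the law of $\theta\zeta$ with respect to the law of $\theta''\zeta$ is then
\[
a\sum_i\Bigl(\frac{\theta_i}{\theta_i''}-1-\log\frac{\theta_i}{\theta''_i}\Bigr),
\]
which tends to zero in probability. By Pinsker's inequality, $\dtv(\theta\zeta,\theta''\zeta)\to0$.

The vector $\vartheta=(\theta'_i)_{i\notin J}$ satisfies w.h.p.\ the assumptions of Proposition~\ref{Pmix}. This follows from Proposition~\ref{Ptheta}(iii)--(iv) and from
\[
\Bigl|\sum_{i\notin J}(\theta_i'-1)\Bigr|=\Bigl|\sum_{i\in J}(\theta_i'-1)\Bigr|\le n^{1/4}\Bigl(\sum_{i\in J}(\theta_i'-1)^2\Bigr)^{1/2}.
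\]
By exchangeability, an independent uniform permutation of the coordinates in $J^c$ does not change the law of $\theta''\zeta$. Perform such a permutation, and apply Proposition~\ref{Pmix} conditionally on $H$. With $I=\{i\notin J:\theta_i'>3/2\}$, we get
\[
d_n(w,k)\le P\{\theta_i'\zeta_i>(1-\eta)\log n\text{ for some }i\in I\}+o(1).
\]

The set $I$ is independent of $\zeta$, and w.h.p.\ $|I|\le n^{\eta/4}$. Since $P\{\zeta_1>\eta\log n\}\le2^an^{-\eta/2}$, w.h.p.\ $\zeta_i\le\eta\log n$ for all $i\in I$. Up to an event of vanishing probability, the event in the last display thus implies $\max_i\zeta_i(\theta'_i-1)>(1-2\eta)\log n$. By Proposition~\ref{Ptheta}(ii), it then implies $a\max_iD_i'>(1-3\eta)\log n$. Proposition~\ref{Pext}(i) yields
\begin{equation}\label{upper}
d_n(w,k)\le1-\Pi\bigl(e^{-c}w'/(1-3\eta)\bigr)+o(1).
\end{equation}
Letting $\eta\downarrow0$ in \eqref{lower} and \eqref{upper}, and using Lemma~\ref{Lprod}, proves the theorem for the exchange chain.

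\emph{Kac's walk.}
After a uniform rotation, the selected pair equals $(x_i^2+x_j^2)^{1/2}(\cos\varphi,\sin\varphi)$, where $\varphi$ is uniform and independent of the past. The variable $\cos^2\varphi$ has law $\mathrm{Beta}(1/2,1/2)$. The signs of $\cos\varphi$ and $\sin\varphi$ are fair, independent of each other and of $\cos^2\varphi$.

So the squared coordinates $W$ follow the exchange chain with $a=1/2$. Moreover, the walk after $k$ steps can be coupled with $(\epsilon_i\sqrt{W_i})_i$, where the $\epsilon_i$ are independent fair signs independent of $W$, so that the two agree if every coordinate has been selected. The uniform law on the sphere has the same form, with $W$ of law $\pi_n$. Hence
\[
d_n(w,k)\le d_n^{\mathrm{Kac}}(x,k)\le d_n(w,k)+ne^{-t}.
\]
Finally $ne^{-t}\to0$, because $v<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
(i) Adding zero coordinates shows that $\inf_{w\in\Delta_n}\Pi(e^{-c}w)$ is nonincreasing in $n$. The ordered finite probability vectors are dense in $\mathcal W$ for the supremum norm: truncate a sequence, and spread the missing mass over many coordinates. By Lemma~\ref{Lprod}, the infimum therefore converges to $1-\Psi(c)$. Now apply Theorem~\ref{T1}.

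(ii) Continuity of $\Psi$ follows from Lemma~\ref{Lprod}. Since $w_j\le1/j$ on $\mathcal W$, this set is compact for the supremum norm, so the infimum in \eqref{defPsi} is attained at some $w$. The minimum is positive, and $w\ne0$ because $\Phi(e^{-c})<1$. As $\Phi$ is strictly decreasing, $\Pi(e^{-c'}w)<\Pi(e^{-c}w)$ for $c'<c$. Thus $\Psi$ is strictly decreasing. The bounds
\[
1-\Phi(e^{-c})\le\Psi(c)\le\sup_{w\in\mathcal W}\sum_j\bigl(1-\Phi(e^{-c}w_j)\bigr)\le Ce^{-2c}
\]
show that its range is $(0,1)$. The expansion of $k_{\mathrm{mix}}(\varepsilon)$ follows from (i), since the distance to equilibrium is nonincreasing in $k$.

(iii) The function $\kappa(y)=-\log\E e^{-yZ}$ is concave. By Proposition~\ref{Pself}(iii), it is equivalent to a multiple of $y\log(1/y)$ as $y\downarrow0$. Hence
\[
y\kappa'(y)\ge\kappa(2y)-\kappa(y)=(1+o(1))\kappa(y).
\]
Since $s_*>1$, it follows that $-x^{-1}\log\Phi(x)=x^{-1}\kappa(x^{s_*})$ is increasing on some interval $(0,x_0]$. For $x\le x_0$ and $w\in\mathcal W$ this gives $\Phi(xw_j)\ge\Phi(x)^{w_j}$, and so $\Pi(xw)\ge\Phi(x)$. Equality holds for $w=(1,0,0,\dots)$, and the asymptotics of $\Psi$ follow from Proposition~\ref{Pself}(iii).
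\end{proof}

\begin{thebibliography}{99}

\bibitem{Aid} E. A\"{\i}d\'ekon, Convergence in law of the minimum of a branching random walk, \emph{Ann. Probab.} \textbf{41} (2013), 1362--1426.

\bibitem{BL} F. Bassetti and L. Ladelli, Self-similar solutions in one-dimensional kinetic models: a probabilistic view, \emph{Ann. Appl. Probab.} \textbf{22} (2012), 1928--1961.

\bibitem{BBM} K. Bogus, D. Buraczewski and A. Marynych, Self-similar solutions of kinetic-type equations: the boundary case, \emph{Stochastic Process. Appl.} \textbf{130} (2020).

\bibitem{BKM} D. Buraczewski, K. Kolesko and M. Meiners, Self-similar solutions to kinetic-type evolution equations: beyond the boundary case, \emph{Electron. J. Probab.} \textbf{26} (2021).

\bibitem{CQS} P. Caputo, M. Quattropani and F. Sau, A universal cutoff phenomenon for mean-field exchange models, preprint (2025).

\bibitem{CCL} E. A. Carlen, M. C. Carvalho and M. Loss, Determination of the spectral gap for Kac's master equation and related stochastic evolution, \emph{Acta Math.} \textbf{191} (2003), 1--54.

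\bibitem{CLL} E. A. Carlen, E. H. Lieb and M. Loss, An inequality of Hadamard type for permanents, \emph{Methods Appl. Anal.} \textbf{13} (2006).

\bibitem{CDSZ} S. Chatterjee, P. Diaconis, A. Sly and L. Zhang, A phase transition for repeated averages, \emph{Ann. Probab.} \textbf{50} (2022), 1--17.

\bibitem{DFG} A. De Masi, P. A. Ferrari and D. Gabrielli, Hidden temperature in the KMP model, \emph{J. Stat. Phys.} \textbf{191} (2024).

\bibitem{DL} R. Durrett and T. M. Liggett, Fixed points of the smoothing transformation, \emph{Z. Wahrsch. Verw. Gebiete} \textbf{64} (1983), 275--301.

\bibitem{GRT} C. Giardin\`a, F. Redig and B. van Tol, Intertwining and propagation of mixtures for generalized KMP models and harmonic models, \emph{J. Stat. Phys.} \textbf{192} (2025).

\bibitem{HN} Y. Han and J. Niles-Weed, Approximate independence of permutation mixtures, preprint (2024).

\bibitem{JM} V. Jain and C. Mizgerd, Total variation cutoff for Kac's walk on the sphere, preprint (2026). Cited from memory.

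\bibitem{Jan} E. Janvresse, Spectral gap for Kac's model of Boltzmann equation, \emph{Ann. Probab.} \textbf{29} (2001), 288--304.

\bibitem{Jiang} Y. Jiang, Total variation bound for Kac's random walk, \emph{Ann. Appl. Probab.} \textbf{22} (2012), 1712--1727.

\bibitem{Kac} M. Kac, Foundations of kinetic theory, in \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.}, Vol. III, Univ. California Press, 1956, 171--197.

\bibitem{KMP} C. Kipnis, C. Marchioro and E. Presutti, Heat flow in an exactly solvable model, \emph{J. Stat. Phys.} \textbf{27} (1982), 65--74.

\bibitem{McKean} H. P. McKean, Speed of approach to equilibrium for Kac's caricature of a Maxwellian gas, \emph{Arch. Ration. Mech. Anal.} \textbf{21} (1966), 343--367.

\bibitem{PS} N. S. Pillai and A. Smith, Kac's walk on $n$-sphere mixes in $n\log n$ steps, \emph{Ann. Appl. Probab.} \textbf{27} (2017), 631--650.

\bibitem{Smith} A. Smith, A Gibbs sampler on the $n$-simplex, \emph{Ann. Appl. Probab.} \textbf{24} (2014), 114--130.

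\end{thebibliography}
\end{document}
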